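# The contact process has a weak survival phase on every nonamenable quasi-transitive graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every nonamenable quasi-transitive graph the thresholds for global and local survival of the contact process satisfy $\lambda_1<\lambda_2$. More strongly, the two-point operator decays exponentially in $\ell^2$ norm at $\lambda_1$ and slightly above it. We also show that the transition at $\lambda_1$ has mean-field exponents. No assumption is made on degree, Cheeger constant or unimodularity.

## 1. Introduction

Let $G=(V,E)$ be an infinite, connected, locally finite simple graph. It is *quasi-transitive* if $\mathrm{Aut}(G)$ has finitely many vertex orbits. It is *nonamenable* if, for some $\iota>0$, every finite $A\subset V$ has at least $\iota|A|$ neighbours outside $A$.

In the contact process, each infected vertex recovers at rate $1$ and infects each neighbour at rate $\lambda$. Let $\xi_t^A$ be the infected set at time $t$ when $A$ is initially infected. Put $p_t^\lambda(x,y)=\mathbb P_\lambda(y\in\xi_t^x)$ and
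$$\lambda_1=\inf\{\lambda:\mathbb P_\lambda(\xi_t^x\ne\emptyset\text{ for all }t)>0\},$$
$$\lambda_2=\inf\{\lambda:\mathbb P_\lambda(x\in\xi_t^x\text{ for arbitrarily large }t)>0\}.$$
For $\lambda_1<\lambda<\lambda_2$ the process *survives weakly*: it can live forever, but it eventually leaves every finite set. On $\mathbb Z^d$ this interval is empty [BG]. Lyons [Ly] raised the possibility that, among transitive graphs, weak survival occurs exactly on the nonamenable ones.

### Previous results

To my knowledge, the best previous results are these.

- **Trees.** The inequality $\lambda_1<\lambda_2$ was proved for regular trees of degree at least $4$ by Pemantle [P], and for degree $3$ by Liggett [Li1]. Stacey [St] gave a unified proof covering some further trees. Huang [Hua] treated periodic trees; see [F] for recent work on these.
- **Highly nonamenable graphs.** Schonmann [Sc2] proved $\lambda_1<\lambda_2$ when the Cheeger constant is sufficiently large relative to the degree.
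- **Critical behaviour.** Mean-field behaviour is known on regular trees [MSZ, W, BW, Sc1] and on highly nonamenable unimodular transitive graphs [Sc2]. For general nonamenable groups, Swart [Sw1] proved that the critical process dies out.

Exponential growth and bounded degree alone do not imply $\lambda_1<\lambda_2$ [PS]. The analogous conjecture $p_c<p_u$ for unoriented bond percolation was recently proved by OpenAI [O]. That theorem does not cover the contact process, which is an oriented model in space-time.

### New results

Throughout, $G$ is nonamenable and quasi-transitive, and $\|\cdot\|$ is the operator norm on $\ell^2$ of counting measure.

**Theorem 1.** *There are $\lambda'>\lambda_1$ and $c,C>0$ such that $\|p_t^\lambda\|\le Ce^{-ct}$ for all $t\ge0$ and $\lambda\le\lambda'$. In particular, $\lambda_1<\lambda_2$.*

**Theorem 2.** *The following hold, with constants depending only on $G$.*

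1. $\mathbb E_{\lambda_1}|\xi_t^A|\asymp|A|$ *for all finite $A$ and all $t\ge0$.*
2. $\mathbb P_{\lambda_1}(\xi_t^x\neq\emptyset)\asymp(1+t)^{-1}$.
3. $\mathbb P_\lambda(\xi_t^x\ne\emptyset\text{ for all }t)\asymp\lambda-\lambda_1$ *as $\lambda\downarrow\lambda_1$.*
4. $\int_0^\infty\mathbb E_\lambda|\xi_t^x|\,dt\asymp(\lambda_1-\lambda)^{-1}$ *as $\lambda\uparrow\lambda_1$.*

Both theorems apply to every Cayley graph of every finitely generated nonamenable group. Theorem 1 settles the nonamenable direction of Lyons's question. The amenable direction is not addressed here.

### Method

The starting point is Dickson's proof of non-uniqueness for hyperbolic random connection models [D]. Following Hutchcroft [Hut], he places an $L^2$ threshold between the two transitions. He separates it from the lower one by showing that a stretched-out kernel has $L^2$ norm negligible compared with its mass. In [D] a large scaling parameter does the stretching, and the spherical transform computes the norm.

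We use the same comparison of norm and mass, but make the critical process do the stretching.

- Section 3 constructs rules that select an infected point. Given success, the law of that point has small $\ell^2$ operator norm $\sigma$. The success probability is at least $\sigma^\eta$, with $\eta$ arbitrarily small.
- Section 4 deduces that every space-time set has almost maximal capacity.
- Section 5 turns this into an operator bound, in the spirit of Maz'ya's capacitary inequalities.

Amplified selection rules also appear in [O], as "local endpoint maps". There they are built by exchanging pieces of independent percolation configurations, and are followed by a triangle estimate and a deformation argument. Here the amplification uses the Markov property, and the capacity argument replaces the later steps. No result of [D] or [O] is used.

## 2. Preliminaries

Let $d$ be the maximum degree and let $b_r=\max_x|B(x,r)|$ be the maximum volume of a ball of radius $r$.

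For a nonnegative kernel $K$, let $K^*$ be its transpose and $[K]$ the supremum of all its row and column sums. Products of kernels are matrix products. Inequalities, minima and positive parts are entrywise. Both $\|\cdot\|$ and $[\cdot]$ are monotone and submultiplicative, and $\|K\|\le[K]$ by the Schur test. *Invariant* means invariant under $\mathrm{Aut}(G)$.

We use the graphical representation on $V\times\mathbb R$ [Li2], with recovery marks at rate $1$ and arrows at rate $\lambda$. Write $(x,s)\to(y,t)$ if there is an infection path. The process is additive: $\xi_t^A=\bigcup_{x\in A}\xi_t^x$. Time reversal gives the duality
$$\mathbb P(\xi_t^A\cap A'\ne\emptyset)=\mathbb P(\xi_t^{A'}\cap A\neq\emptyset).$$
Thus $p_t$ is symmetric and invariant. The Markov property gives
$$p_{s+t}\le p_sp_t,\qquad p_{s+t}(x,z)\ge p_s(x,y)p_t(y,z).\tag{1}$$

For a function $f$ on finite sets, put $\nabla_xf(A)=f(A\cup\{x\})-f(A\setminus\{x\})$. Let $\deg_A(x)$ be the number of neighbours of $x$ in $A$. The generator is
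$$L_\lambda f(A)=\lambda\sum_{x\notin A}\deg_A(x)\nabla_xf(A)-\sum_{x\in A}\nabla_xf(A).$$
The number of vertices infected by time $t$ is dominated by a Yule process of rate $\lambda d$. This justifies Dynkin's formula for functions of polynomial growth in $|A|$; see [Sw1, §2].

Let $m_t=[p_t]=\max_x\mathbb E|\xi_t^x|$. Then $m_{s+t}\le m_sm_t$ and $m_t\le e^{(\lambda d-1)t}$. Define
$$\lambda_c=\sup\{\lambda:m_t<1\text{ for some }t\}.$$
Below $\lambda_c$ the function $m_t$ decays exponentially, so $1/d\le\lambda_c\le\lambda_1$. Also $\lambda_1\le1/\iota$, by comparing $|\xi_t|$ with a biased random walk. Dominated convergence in the monotone coupling gives, for fixed $t$,
$$[p_t^\lambda-p_t^{\lambda_c}]\to0\quad\text{as }\lambda\downarrow\lambda_c.\tag{2}$$

**From now on $\lambda=\lambda_c$ unless stated otherwise.** Part (c) of the next lemma is sharpness of the transition, due to [AJ] for transitive graphs. Our proof follows an idea of [Sw2].

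**Lemma 3.**

(a) *$m_t\ge1$ for all $t$, and $m_t=e^{o(t)}$.*

(b) *There is an increasing submodular function $h$ on finite sets with $h(\emptyset)=0$, $\max_xh(\{x\})=1$ and $L_{\lambda_c}h=0$.*

(c) *For $\lambda>\lambda_c$, the survival probability from $x$ is at least $1-(\lambda_c/\lambda)^{h(\{x\})}$. Hence $\lambda_1=\lambda_c$.*

*Proof.* (a) If $m_t<1$, then (2) contradicts the definition of $\lambda_c$.

Now add independent recovery marks at rate $\varepsilon$. A given path of duration $t$ avoids them with probability $e^{-\varepsilon t}$. The new process is a time change of the process with rate $\lambda_c/(1+\varepsilon)$, so its expected size is bounded. Thus $m_t\le C_\varepsilon e^{\varepsilon t}$.

(b) For $\alpha>0$ put
$$h_\alpha(A)=\int_0^\infty e^{-\alpha t}\,\mathbb E|\xi_t^A|\,dt,\qquad z_\alpha=\max_xh_\alpha(\{x\}).$$
By (a) and quasi-transitivity, $c/\alpha\le z_\alpha<\infty$. By additivity, $h_\alpha$ is increasing and submodular, and $h_\alpha(A)\le z_\alpha|A|$. Also $L_{\lambda_c}h_\alpha(A)=\alpha h_\alpha(A)-|A|$. Take $h$ to be a pointwise limit of $h_\alpha/z_\alpha$ along a sequence $\alpha\downarrow0$.

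(c) By (b), $0\le\nabla_xh\le1$ and
$$D(A):=\sum_{x\in A}\nabla_xh(A)=\lambda_c\sum_{x\notin A}\deg_A(x)\nabla_xh(A).\tag{3}$$
For $\lambda=e^\theta\lambda_c$ with $\theta>0$, convexity gives
$$e^{\theta h}L_\lambda e^{-\theta h}\le-e^\theta(1-e^{-\theta})D+(e^\theta-1)D=0.$$
So $e^{-\theta h(\xi_t)}$ is a supermartingale, and the extinction probability is at most $e^{-\theta h(\{x\})}$. ∎

For integers $T\ge1$ define, with sums over integer times,
$$\chi_T=\sum_{t=0}^Tm_t,\qquad H_T(x,y)=\sum_{t,t'=0}^T\mathbb E\big[\mathbf 1\{y\in\xi_t^x\}\,|\xi_{t'}^x|\big].$$
By Lemma 3, $T+1\le\chi_T=e^{o(T)}$. The next lemma is a version of the tree-graph inequality of [AN].

**Lemma 4.** *Let $J=I+\lambda_c\mathrm{Adj}$, where $\mathrm{Adj}$ is the adjacency matrix. Then*
$$\mathbb P(y\in\xi_t^x,\,z\in\xi_{t'}^x)\le p_t(x,y)p_{t'}(x,z)+\int_0^{t\wedge t'}\sum_v(p_sJ)(x,v)\,p_{t-s}(v,y)\,p_{t'-s}(v,z)\,ds.\tag{4}$$
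*Consequently $[H_T]\le C\chi_T^3$.*

*Proof.* Consider the conditional probabilities of the two events given the process up to time $s\le t\wedge t'$. These are bounded martingales of finite variation, so their covariance is the expected sum of the products of their jumps. When $v$ changes state at time $s$, additivity bounds the jumps by $p_{t-s}(v,y)$ and $p_{t'-s}(v,z)$. The expected rate of this change is at most $(p_sJ)(x,v)$. This proves (4).

For real $u\ge0$ we have $m_u\le Cm_{\lfloor u\rfloor}$. Summing (4) over $z,t',t$ therefore gives
$$H_T\le C\chi_T\sum_{t=0}^T\Big(p_t+\int_0^tp_sJp_{t-s}\,ds\Big).$$
The row and column sums of the right side are at most $C\chi_T^3$. ∎

**Restriction to one orbit.** Fix an orbit $O\subset V$ and a nearest-point map $\pi:V\to O$. This map moves points a bounded distance and is boundedly many-to-one. By (1),
$$p_t(x,y)\le Cp_{t+2}(\pi x,\pi y).\tag{5}$$
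Put $\bar m_t=\mathbb E|\xi_t^o\cap O|$ for $o\in O$. For $t\ge2$, (5) gives $m_t\le m_2m_{t-2}\le C\bar m_t$. For $t\le2$ we have $\bar m_t\ge e^{-2}$. Since the orbit was arbitrary,
$$\bar m_t\ge cm_t,\qquad \mathbb E|\xi_t^x|\ge cm_t\quad\text{for all }x,t.\tag{6}$$

Given integers $1\le\ell\le T$, we will write
$$n=\lfloor T/\ell\rfloor,\qquad\Gamma=\sum_{j=0}^{n-1}p_{j\ell},\qquad g=\sum_{j=0}^{n-1}\bar m_{j\ell}.$$
Every row and column of $\Gamma|_{O\times O}$ sums to $g$. Every integer in $[0,T]$ has the form $j\ell+u$ with $j<n$ and $0\le u\le2\ell$. Submultiplicativity and (6) thus give
$$\max\{1,\ c\chi_T/\chi_{2\ell}\}\le g\le\chi_T.\tag{7}$$

## 3. Spreading at almost no cost

Let $X=O\times\mathbb Z$. For $v\in V$ and $i\in\mathbb Z$, the *cell* $(v,i)$ consists of the recovery marks at $v$ and the arrows out of $v$ during $(i,i+1]$. Different cells are independent.

A **rule of range $R$** specifies a randomized procedure for each $x\in O$. Started at $(x,0)$, the procedure reads the cells in $B(x,R)\times\{i\}$ for $i=0,1,\dots$, one layer at a time. It stops at an integer time $\tau\in[1,R]$, having read the layers $i<\tau$. It then either fails, or outputs a point $(y,\tau)\in X$ with $y\in B(x,R)$ and $(x,0)\to(y,\tau)$. From $(x,s)$ we use the time-shifted procedure. Each use has its own independent auxiliary randomness.

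Let $0<w<1$, and let $M$ be an invariant doubly stochastic kernel on $O$. A rule has **type $(w,M)$** if from $x$ it outputs the site $y$ with probability exactly $wM(x,y)$. If a rule does so with probability at least $wM(x,y)$, then randomly rejecting outputs gives a rule of type $(w,M)$. We call this *thinning*.

**Proposition 5.** *For every $\eta>0$ there is a rule of some type $(w,M)$ with $\|M\|<1$ and $w\ge\|M\|^\eta$.*

We first study repeated applications of a fixed rule.

### Chains

Fix a rule of range $R$ and type $(w,M)$. Let $\mu(a,b)$ be the probability that it outputs $b\in X$ when started at $a\in X$. By time homogeneity, all row and column sums of $\mu$ equal $w$. Moreover,
$$\|\mu\|_{\ell^2(X)\to\ell^2(X)}\le w\|M\|.\tag{8}$$
Indeed, if $F(x)=\|f(x,\cdot)\|_{\ell^2(\mathbb Z)}$, Minkowski's inequality gives $\|\mu f(x,\cdot)\|_{\ell^2(\mathbb Z)}\le wMF(x)$.

Fix $k\ge1$ and put
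$$\ell=kR,\qquad\delta=\frac1{4k^2b_{2R}}.$$
A **chain** applies the rule $k$ times, each stage starting from the previous output. It fails as soon as a stage fails. Successive stages read disjoint time layers, so a chain from $a$ ends at $b$ with probability $\mu^k(a,b)$. It lasts at most time $\ell$.

The *record* of a chain consists of its auxiliary randomness and the cells it read, with their contents. Its *trace* is the union of the balls $B(u,R)$ over the starting sites $u$ of its stages. Different chains use the same graphical representation and independent auxiliary randomness.

Let $q(v,z)=\mathbb P(\{v\}\times[0,\ell]\to(z,\ell))$. By time reversal, this is the probability that $\xi^z$ infects $v$ by time $\ell$. An infected vertex stays infected until the next integer time with probability at least $e^{-1}$. Hence $q\le e\sum_{t=0}^\ell p_t$ and $[q]\le e\chi_\ell$.

**Lemma 6.** *Run a chain from $(x,s)$, with record $\mathcal R$ and trace $S$. Let $S^+$ consist of $S$ and its neighbours.*

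(a) *Let $A\subset O$ be finite, let $U\subset X$, and put $\psi=\mu^k\mathbf 1_U$. Then*
$$\sum_{x'\in A\setminus\{x\}}\mathbb P\big(\text{the chain from }(x',s)\text{ ends in }U\mid\mathcal R\big)\le\sum_{x'\in A}\psi(x',s)+k^2b_{2R}.$$

(b) *For finite $A\subset V$ and $z\in V$,*
$$\mathbb P\big(A\times\{s\}\to(z,s+\ell)\mid\mathcal R\big)\le\sum_{v\in A}p_\ell(v,z)+\sum_{v\in S^+}q(v,z).$$

*Proof.* Let $\omega$ be the graphical representation. Obtain $\omega'$ by resampling the cells read by the given chain. Given $\mathcal R$, the unread cells have their original product law. So $\omega'$ has the law of $\omega$ and is independent of $\mathcal R$.

(a) The chain from $(x',s)$ behaves identically in $\omega$ and $\omega'$ unless its trace in $\omega'$ meets $S$. In that case one of its stages in $\omega'$ starts within distance $2R$ of a starting site of the given chain. There are at most $kb_{2R}$ such sites $u$. For each of them, the expected number of stages starting at $u$, summed over $x'$, is at most
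$$\sum_{x'\in O}\sum_{i<k}w^iM^i(x',u)\le k.$$

(b) An infection path in $\omega$ that avoids $S$ is also a path in $\omega'$. If it visits $S$ and $z\notin S$, then its portion after last leaving $S$ starts in $S^+$ and is a path in $\omega'$. If $z\in S$, the bound holds because $q(z,z)=1$. ∎

### Proof of Proposition 5

Call $\eta$ *attainable* if the conclusion holds for it.

**Some $\eta$ is attainable.** The $r$-neighbourhood of a finite $A\subset O$ has at least $(1+\iota)^r|A|$ vertices. Applying $\pi$, we see that for a sufficiently large constant $R$, at least $2|A|$ points of $O$ lie within distance $R$ of $A$. So the graph on $O$ joining distinct points at distance at most $R$ is regular and nonamenable. Its simple random walk kernel $M$ has $\|M\|<1$, by Cheeger's inequality [LP, Theorem 6.7].

From $x$, choose $y$ according to $M(x,\cdot)$, and output $(y,1)$ if $(x,0)\to(y,1)$ inside $B(x,R)$. The probability of this connection is bounded below. Thinning gives a rule of type $(w,M)$ for some $w>0$.

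**If $\eta$ is attainable, so is $6\eta/7$.** This will complete the proof. The idea is that a critical outbreak provides many attempts at a chain.

Fix a rule attaining $\eta$, of type $(w,M)$ and range $R$, and let $k\to\infty$. Constants may depend on the rule but not on $k$.

Let $T=n\ell$ be the largest multiple of $\ell$ with $\chi_T\le w^{-k/6}$. Since $\chi_{2\ell}=e^{o(k)}$, we have $n\ge1$ for large $k$. From $\chi_{T+\ell}\le\chi_T\chi_\ell$ and (7),
$$w^{-k/6}e^{-o(k)}\le g\le\chi_T\le w^{-k/6}.\tag{9}$$

*The new rule.* Fix $y\in O$ and write $\xi=\xi^y$. In round $j\in\{0,\dots,n-1\}$, each $x\in\xi_{j\ell}\cap O$ independently launches a chain from $(x,j\ell)$ with probability $\delta$. Let $F_j$ be the event that some chain launched in round $j$ succeeds. Let $\mathcal F_j$ be generated by the cells before time $j\ell$ and the auxiliary randomness of earlier rounds. Then $F_j\in\mathcal F_{j+1}$.

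Let $\tilde\xi\subset\xi$ be the process confined to $B(y,r)$, with $r$ chosen below. The new rule follows only the chains launched from $\tilde\xi$. It outputs the endpoint of the first of these to succeed, breaking ties in a fixed order. If none succeeds, it fails at time $T$. This is a rule of range $r+T$.

*Its output law.* Fix $j<n$ and $x,z\in O$. Consider the event that

- $x\in\tilde\xi_{j\ell}$ and none of $F_0,\dots,F_{j-1}$ occurs;
- $x$ launches a chain in round $j$, and this chain ends at site $z$;
- no other chain launched in round $j$ succeeds.

On this event the new rule outputs the site $z$, because chains of later rounds end after time $(j+1)\ell$. These events are disjoint for different $(j,x)$. By Lemma 6(a) with $U=X$, given $\mathcal F_j$ and the first condition, the other two conditions have probability at least
$$\delta w^kM^k(x,z)\,\big(\tfrac34-w^k|\xi_{j\ell}|\big)_+.$$
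Define
$$\Gamma_r(y,x)=\sum_{j<n}\mathbb P(x\in\tilde\xi_{j\ell}),\qquad\Delta(y,x)=\sum_{i<j<n}\mathbb P(F_i,\ x\in\xi_{j\ell}).$$
Taking expectations and summing over $j$ and $x$ gives
$$\mathbb P(\text{output site is }z)\ge\delta w^k\sum_{x\in O}\big(\tfrac34\Gamma_r-w^kH_T-\Delta\big)_+(y,x)\,M^k(x,z).\tag{10}$$

*The error terms.* For $x'\in O$ and $v\in V$ put
$$K(x',v)=\sum_{i<k}\ \sum_{u\in O\cap B(v,R+1)}M^i(x',u),$$
and put $K(x',v)=0$ for $x'\notin O$. Then $[K]\le kb_{R+1}$. The probability that a chain from $x'$ succeeds and has $v\in S^+$ is at most $w^kK(x',v)$.

A union bound over the successful chain, followed by Lemma 6(b), gives for $z\in V$
$$\mathbb P(F_i,\ z\in\xi_{(i+1)\ell}\mid\mathcal F_i)\le w^k|\xi_{i\ell}|\sum_{v\in\xi_{i\ell}}p_\ell(v,z)+w^k\sum_{x'\in\xi_{i\ell}}(Kq)(x',z).$$
Apply the Markov property at time $(i+1)\ell$ and sum over $i<j<n$. We obtain
$$w^kH_T+\Delta\le\mathcal E:=w^k\big(H_T+H_Tp_\ell\Gamma+\Gamma Kq\Gamma\big).$$
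The kernel $\mathcal E$ is invariant and does not depend on $r$. Each of $[\Gamma]$, $m_\ell$, $\chi_\ell$ and $k$ is at most $\chi_T$. Lemma 4 and (9) therefore give
$$[\mathcal E]\le Cw^k\chi_T^5\le Cw^{k/6}\to0.$$

*Symmetrization.* On $O\times O$ put
$$Q=\big(\tfrac34\min\{\Gamma_r,\Gamma_r^*\}-\mathcal E-\mathcal E^*\big)_+.$$
This kernel is symmetric and invariant, so all its row and column sums equal a single number $g'$.

As $r\to\infty$, we have $\min\{\Gamma_r,\Gamma_r^*\}\uparrow\Gamma$. Choose $r$ so that the row sums of this minimum on $O$ are at least $2g/3$. Then $g'\ge g/2-2[\mathcal E]\ge g/4$ for large $k$.

By (10) and thinning, there is a rule of type $(w',M')$ with
$$w'=\delta w^kg/4,\qquad M'=(Q/g')M^k.$$
The kernel $M'$ is invariant and doubly stochastic, and $\|M'\|\le\|M\|^k<1$. By (9), for large $k$,
$$1>w'\ge w^{5k/6}e^{-o(k)}\ge w^{6k/7}\ge\|M\|^{6\eta k/7}\ge\|M'\|^{6\eta/7}.\qquad∎$$

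## 4. Every set has almost maximal capacity

For $a=(x,s)\in X$ and finite $U\subset X$, let $f_U^T(a)$ be the probability that $a\to u$ for some $u\in U$ with time coordinate in $[s,s+T]$. Define
$$\mathrm{Cap}_T(U)=\sum_{a\in X}f_U^T(a),\qquad\kappa_T=\inf_{0<|U|<\infty}\frac{\mathrm{Cap}_T(U)}{|U|}.$$
A union bound gives $\mathrm{Cap}_T(U)\le\chi_T|U|$.

**Proposition 7.** *As $T\to\infty$, we have $\chi_T^{1-o(1)}\le\kappa_T\le T+1$. Consequently*
$$1\le\Lambda_T:=\chi_{2T}/\kappa_T\le T^{o(1)}.$$

*Proof.* **Lower bound.** Fix $\eta>0$ and a rule from Proposition 5, and put $\sigma=\|M\|$. Let $\beta=\chi_T^{-4}$, and let $k$ be the least integer with $\sigma^{2k}\le\beta/2$. Define $\ell,\delta,n,g$ as before.

Since $k=O(\log\chi_T)=o(T)$, we have $\ell\le T$ for large $T$. Also $\chi_{2\ell}=\chi_T^{o(1)}$. Using (7) and $w\ge\sigma^\eta$,
$$\delta\ge\chi_T^{-o(1)},\qquad g\ge\chi_T^{1-o(1)},\qquad w^k\ge c\chi_T^{-2\eta}.\tag{11}$$

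Given a finite $U\subset X$, let $\psi=\mu^k\mathbf 1_U$. By (8),
$$\|\psi\|_1=w^k|U|,\qquad\|\psi\|_2^2\le w^{2k}\sigma^{2k}|U|\le\tfrac\beta2w^k|U|.$$
So the truncation $\varphi=\psi\mathbf 1\{\psi\le\beta\}$ keeps at least half of the mass:
$$\|\varphi\|_1\ge w^k|U|/2.\tag{12}$$

Let $A\subset X$ be a finite set of points with a common time coordinate, and write $\psi(A)=\sum_{a\in A}\psi(a)$. Launch a chain from each point of $A$ independently with probability $\delta'=\min\{\delta,1/(4\psi(A))\}$. By Lemma 6(a), the probability that exactly one launched chain ends in $U$ is at least $\delta'\psi(A)(\frac34-\delta'\psi(A))$. Since $\delta\le1/4$,
$$\mathbb P(A\to U\text{ within time }\ell)\ge\tfrac\delta2\min\{1,\varphi(A)\}.\tag{13}$$

Now fix $a=(y,s)\in X$. For $j<n$, let $A_j$ be the set of points of $X$ at time $s+j\ell$ that are reached from $a$. Let $E_j$ be the event that $A_j\to U$ within time $\ell$, and put $Z_a=\sum_{j<n}\varphi(A_j)$. Pointwise,
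$$\min\{1,Z_a\}\le\mathbf 1\Big\{\bigcup_jE_j\Big\}+\sum_{j<n}\min\{1,\varphi(A_j)\}\,\mathbf 1\{\text{none of }E_0,\dots,E_{j-1}\text{ occurs}\}.$$
By the Markov property and (13), the $j$th summand has expectation at most $2/\delta$ times the probability that $E_j$ is the first of these events to occur. Hence
$$\frac3\delta f_U^T(a)\ge\mathbb E\min\{1,Z_a\}\ge\mathbb EZ_a-\mathbb EZ_a^2.$$

We sum this over $a\in X$. Using $\varphi\le\beta$ for one factor of $Z_a^2$,
$$\sum_a\mathbb EZ_a=g\|\varphi\|_1,\qquad\sum_a\mathbb EZ_a^2\le\beta[H_T]\,\|\varphi\|_1.$$
By Lemma 4, $\beta[H_T]\le1/2\le g/2$ for large $T$. Now (11) and (12) give, uniformly in $U$,
$$\mathrm{Cap}_T(U)\ge\tfrac1{12}\delta gw^k|U|\ge\chi_T^{1-2\eta-o(1)}|U|.$$
Since $\eta$ was arbitrary, the lower bound follows.

**Upper bound.** For finite $A\subset O$, duality gives
$$\kappa_T|A|\le\mathrm{Cap}_T(A\times\{0\})=\sum_{t=0}^T\mathbb E|\xi_t^A\cap O|.$$
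Taking $A=\xi_s^o\cap O$ and using the Markov property yields $\kappa_T\bar m_s\le\sum_{t=0}^T\bar m_{s+t}$. Multiply by $e^{-\alpha s}$ and sum over integers $s\ge0$. The sums converge by Lemma 3(a), so $\kappa_T\le(T+1)e^{\alpha T}$. Let $\alpha\downarrow0$.

Since $\chi_T\ge T+1$, the two bounds show that $\chi_T$ and $\kappa_T$ are both $T^{1+o(1)}$. ∎

## 5. Proof of Theorem 1

Put $P_T=\sum_{t=0}^Tp_t$ and write $\chi=\chi_T$.

**Step 1: a weak-type inequality.** Let $W\subset X$ be finite and let $u\in(0,1]$. The set $U=\{a\in X:f_W^T(a)\ge u\}$ is finite, because $f_W^T$ is summable.

Stop the process at the first integer time at which it meets $U$. The Markov property gives $f_W^{2T}\ge uf_U^T$. Summing over $X$ gives $\chi_{2T}|W|\ge u\kappa_T|U|$, that is,
$$|\{f_W^T\ge u\}|\le\Lambda_T|W|/u.$$
Integrating over $u$, we obtain for finite $Y\subset X$ and $\varepsilon\in(0,1)$
$$\sum_{a\in Y}f_W^T(a)\le\varepsilon|Y|+\Lambda_T|W|\log(1/\varepsilon).\tag{14}$$

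**Step 2: from hitting probabilities to expectations.** Let $A,A'\subset O$ be finite with $|A|\ge|A'|$. Put
$$Y=A\times\{0,\dots,T\},\qquad Y'=A'\times\{0,\dots,2T\}.$$
Let $W$ retain each point of $Y'$ independently with probability $\rho=\chi^{-3}$. Let $N_a$ be the number of points of $Y'$ reached from $a$ within time $T$. Averaging over $W$,
$$\mathbb Ef_W^T(a)=\mathbb E\big[1-(1-\rho)^{N_a}\big]\ge\rho\,\mathbb EN_a-\rho^2\,\mathbb EN_a^2.$$
Moreover,
$$\sum_{a\in Y}\mathbb EN_a=(T+1)\langle\mathbf 1_A,P_T\mathbf 1_{A'}\rangle,\qquad\sum_{a\in X}\mathbb EN_a^2\le[H_T]\,|Y'|\le C\chi^3|Y'|.$$
Average (14) over $W$ with $\varepsilon=\chi^{-6}$, and divide by $\rho(T+1)$. This gives
$$\langle\mathbf 1_A,P_T\mathbf 1_{A'}\rangle\le\chi^{-3}|A|+C\Lambda_T(\log\chi)\,|A'|.$$
If $|A|\le\chi^3|A'|$, the right side is at most $T^{o(1)}|A'|$ by Proposition 7. If $|A|>\chi^3|A'|$, we use instead the trivial bound $\chi|A'|\le|A|^{1/3}|A'|^{2/3}$. So, uniformly over $|A|\ge|A'|$,
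$$\langle\mathbf 1_A,P_T\mathbf 1_{A'}\rangle\le T^{o(1)}|A|^{1/3}|A'|^{2/3}.\tag{15}$$

**Step 3: the operator norm.** Let $f\ge0$ be finitely supported on $O$. Enumerate $O$ so that $f(x_1)\ge f(x_2)\ge\cdots$. For $i\ge0$ put
$$A_i=\{x_j:2^i\le j<2^{i+1}\},\qquad a_i=2^{i/2}f(x_{2^i}).$$
Then $f\le\sum_i2^{-i/2}a_i\mathbf 1_{A_i}$ and $\sum_ia_i^2\le2\|f\|_2^2$. By (15) and symmetry,
$$\langle f,P_Tf\rangle\le T^{o(1)}\sum_{i,j}2^{-|i-j|/6}a_ia_j\le T^{o(1)}\|f\|_2^2.$$
Since $P_T$ is symmetric with nonnegative entries, its restriction to $O\times O$ has norm at most $T^{o(1)}$. By (5), $P_T(x,y)\le CP_{T+2}(\pi x,\pi y)$, and $\pi$ is boundedly many-to-one. Hence on $\ell^2(V)$ as well,
$$\|P_T\|\le T^{o(1)}.$$

**Step 4: exponential decay.** Fix $T$ so large that $\zeta:=\|T^{-1}\sum_{t=1}^Tp_t\|<1$. By (1), the $j$th power of this average dominates a convex combination of the kernels $p_t$ with integer $t\in[j,jT]$. One of the weights is at least $1/(jT)$. For the corresponding $t$ we get $\|p_t\|\le jT\zeta^j$, which is less than $1$ for large $j$.

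Fix such a $t$. By (2), $\|p_t^{\lambda'}\|<1$ for some $\lambda'>\lambda_c=\lambda_1$. Submultiplicativity and monotonicity give $\|p_s^\lambda\|\le Ce^{-cs}$ for all $s\ge0$ and $\lambda\le\lambda'$.

For these $\lambda$,
$$\mathbb P_\lambda\big(x\in\xi_s^x\text{ for some }s\in[j,j+1]\big)\le e\,p_{j+1}^\lambda(x,x)\le Ce^{-cj}.$$
By Borel–Cantelli, $x$ is almost surely healthy from some time on. Thus $\lambda_2\ge\lambda'>\lambda_1$. ∎

## 6. Proof of Theorem 2

We show that the function $h$ of Lemma 3 and the function $D$ of (3) are both comparable to $|A|$. The exponents then follow from martingale estimates.

**Step 1: assertion 1.** By time reversal,
$$\Xi_t(y,z):=\sum_x\mathbb P(y,z\in\xi_t^x)=\mathbb E|\xi_t^y\cap\xi_t^z|.$$
Summing (4) over $x$ gives $\Xi_t\le p_t^2+C\int_0^tm_s\,p_{t-s}^2\,ds$. By Theorem 1, $\|\Xi_t\|\le Cm_t^*$, where $m_t^*=\sup_{s\le t}m_s$. Duality, Cauchy–Schwarz and (6) give, for finite nonempty $A$,
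$$\mathbb E|\xi_t^A|=\sum_x\mathbb P(\xi_t^x\cap A\ne\emptyset)\ge\frac{\big(\sum_x\mathbb E|\xi_t^x\cap A|\big)^2}{\langle\mathbf 1_A,\Xi_t\mathbf 1_A\rangle}\ge c\,\frac{m_t^2}{m_t^*}\,|A|.\tag{16}$$
Iteration gives $m_{jt}\ge(cm_t^2/m_t^*)^j$. By Lemma 3(a), $cm_t^2\le m_t^*$ for every $t>0$. Taking suprema over bounded intervals gives $\sup_tm_t\le1/c$. Together with (16) and $m_t\ge1$, this proves assertion 1.

It follows that $z_\alpha\asymp1/\alpha$ and $c|A|\le h(A)\le|A|$. The kernel
$$\Theta(y,z)=h(\{y\})+h(\{z\})-h(\{y,z\})$$
is a pointwise limit of $z_\alpha^{-1}\int_0^\infty e^{-\alpha t}\Xi_t\,dt$, so $\|\Theta\|\le C$.

For finite sets $A,F$ and $y\notin A$, additivity gives
$$|\xi_t^y\setminus\xi_t^F|\ge|\xi_t^y\setminus\xi_t^A|-\sum_{z\in F\setminus A}|\xi_t^y\cap\xi_t^z|.$$
Passing to the limit that defines $h$,
$$h(F\cup\{y\})-h(F)\ge\nabla_yh(A)-\sum_{z\in F\setminus A}\Theta(y,z).\tag{17}$$

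**Step 2: $D(A)\ge c|A|$.** By nonamenability and Step 1, there is a constant $r$ such that the $r$-neighbourhood $A^r$ of every finite $A$ satisfies $h(A^r)\ge2|A|$. Submodularity gives
$$\sum_{y\in A^r\setminus A}\nabla_yh(A)\ge h(A^r)-h(A)\ge|A|.\tag{18}$$

For $y\in A^r\setminus A$, choose a shortest path $\gamma$ from $A$ to $y$. It meets $A$ only in its first vertex $x$. Fix $s\in(0,1]$. Let $E_\gamma$ be the event that no arrow enters $\gamma$ from outside during $[0,s]$, and that $(x,0)\to(y,s)$ inside $\gamma$. Its probability is at least some $c_s>0$ that does not depend on $A$ or $y$.

Let $F$ be the state at time $s$ of the process started from $A\setminus\{x\}$ and confined to $V\setminus\gamma$. Then $F\subset\xi_s^A$, and $F$ is independent of $E_\gamma$. On $E_\gamma$ we have $\xi_s^{A\setminus\{x\}}=F$ and $\xi_s^A\supset F\cup\{y\}$.

Put $\phi(z)=\mathbb P(z\in\xi_s^A\setminus A)$. Since $h$ is increasing and $h(\xi_t)$ is a martingale, (17) gives
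$$\nabla_xh(A)=\mathbb E\big[h(\xi_s^A)-h(\xi_s^{A\setminus\{x\}})\big]\ge c_s\,\mathbb E\big[h(F\cup\{y\})-h(F)\big]\ge c_s\big(\nabla_yh(A)-\Theta\phi(y)\big).$$
The Yule bound gives $\|\phi\|_2^2\le\|\phi\|_1\le Cs|A|$. Sum over $y$, noting that each $x$ is used at most $b_r$ times. By (18) and Cauchy–Schwarz,
$$b_rD(A)\ge c_s\big(1-\|\Theta\|\sqrt{Cb_rs}\big)|A|.$$
A sufficiently small fixed $s$ proves the claim. Submodularity also gives $D\le h$, so $D(A)\asymp h(A)\asymp|A|$.

**Step 3: the exponents.** Let $\lambda=(1+\varepsilon)\lambda_c$ with $|\varepsilon|\le1/2$. By (3), $L_\lambda h=\varepsilon D$.

If $\varepsilon<0$, then $\mathbb E_\lambda h(\xi_t^x)\to0$, and Dynkin's formula gives
$$h(\{x\})=|\varepsilon|\int_0^\infty\mathbb E_\lambda D(\xi_t^x)\,dt.$$
This proves assertion 4.

Next, $e^u-1-u\asymp u^2$ for $|u|\le1$, and
$$\sum_{x\in A}(\nabla_xh(A))^2\ge D(A)^2/|A|\ge c|A|.$$
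Hence there are $c_1,C_1>0$ such that, for $0<\theta\le1$,
$$c_1\theta^2h-\varepsilon\theta D\ \le\ e^{\theta h}L_\lambda e^{-\theta h}\ \le\ C_1\theta^2h-\varepsilon\theta D.\tag{19}$$

Suppose $0\le\varepsilon<c_1$. Let $\theta(t)\in(0,1]$ solve $\theta'=\varepsilon\theta-c_1\theta^2$ with $\theta(0)=1$. By (19) and $D\le h$, the process $\exp(-\theta(t-s)h(\xi_s^x))$, $0\le s\le t$, is a submartingale. Since $h\ge c$ on nonempty sets,
$$\mathbb P_\lambda(\xi_t^x\ne\emptyset)\le C\,\mathbb E_\lambda\big[1-e^{-h(\xi_t^x)}\big]\le C\theta(t).$$
For $\varepsilon=0$ we have $\theta(t)=(1+c_1t)^{-1}$. For $\varepsilon>0$ we have $\theta(t)\to\varepsilon/c_1$. This proves the upper bounds in assertions 2 and 3.

The lower bound in assertion 3 is Lemma 3(c). For the lower bound in assertion 2, take $\varepsilon=0$ and $\theta(t)=(1+C_1t)^{-1}$. By (19), the same exponential process is now a supermartingale. Therefore
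$$\mathbb P(\xi_t^x\ne\emptyset)\ge\mathbb E\big[1-e^{-h(\xi_t^x)}\big]\ge1-e^{-\theta(t)h(\{x\})}\ge\frac c{1+t}.\qquad∎$$
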